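\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lem}[theo]{Lemma}
\theoremstyle{definition}
\newtheorem{de}{Definition}[section]
\newtheorem{rem}{Remark}[section]
\newcommand{\T}{\mathbb T}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\A}{\mathcal A}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cH}{\mathcal H}
\newcommand{\cM}{\mathcal M}
\newcommand{\cP}{\mathcal P}
\newcommand{\Y}{\mathcal Y}
\newcommand{\cR}{\mathcal R}
\newcommand{\se}{\mathsf e}
\newcommand{\sg}{\mathsf g}
\newcommand{\sh}{\mathsf h}
\newcommand{\sfq}{\mathsf q}
\newcommand{\sv}{\mathsf v}
\newcommand{\sw}{\mathsf w}
\newcommand{\sK}{\mathsf K}
\newcommand{\be}{\mathbf e}
\newcommand{\bo}{\bar\omega}
\newcommand{\op}{\mathrm{op}}
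\newcommand{\eps}{\varepsilon}
\newcommand{\ps}[1]{\langle #1\rangle}

\title{Hydrodynamic limit and non-equilibrium fluctuations\\ for the disordered harmonic chain with flip noise}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study harmonic chains with stationary ergodic random masses, perturbed by random sign flips and by an exchange noise whose rate may be zero. For almost every realization of the masses, we prove that the energy fluctuations out of equilibrium converge in the diffusive scale to a generalized Ornstein--Uhlenbeck process. We also prove the hydrodynamic limit and local equilibrium, assuming only that the initial empirical profiles converge. This settles a conjecture of Erignoux and Simon. The results include the chain in which only the velocities are flipped, where elongation is a second conserved quantity. The spectral gap and the sector condition are replaced by a resolvent estimate on polynomials of degree at most four.
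\end{abstract}

\tableofcontents

\section{Introduction}

The subject of this article is heat transport in a chain of oscillators with random masses. A purely harmonic chain does not obey Fourier's law, and a common remedy is to add a local noise which conserves the energy. One then expects a complete macroscopic description, valid for almost every sample of the masses. Local equilibrium should set in, the energy should follow a diffusion equation with a non-random coefficient, and its fluctuations should be Gaussian.

For \emph{lattice gases} in a random environment, hydrodynamic limits are obtained in \cite{FM,Q} by Varadhan's non-gradient method. For the exclusion process with bond disorder, an explicit correction of the test functions gives quenched non-equilibrium fluctuations \cite{JL}. Bernardin \cite{B12} used such a correction to derive the heat equation for a linear chain with random flip rates and equal masses.

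For \emph{chains with equal masses} and velocity flips, the unpinned model is treated by the relative entropy method in \cite{Sim}, and at the level of expectations in \cite{KOS18}. Recently Komorowski, Olla and Simon \cite{KOS26} proved a law of large numbers for the time-integrated energy profile of the pinned chain, under a fourth moment condition on the initial data. Equations for the non-equilibrium fluctuations were proposed in \cite{BKLL}. For a related model with exchange noise, volume fluctuations out of equilibrium are studied in \cite{GHM}, where the energy correlations are left open.

With \emph{random masses}, the conductivity is studied in \cite{B08,DLK,BH}. The closest work to ours is that of Erignoux and Simon \cite{ES}. They prove that the \emph{equilibrium} energy fluctuations, \emph{averaged} over i.i.d.\ masses, converge to an Ornstein--Uhlenbeck process. To obtain a weak sector condition they add an exchange noise of rate $\lambda>0$ to the flips, so the velocity-flip chain which motivates their work is not covered. They conjecture the hydrodynamic limit and the propagation of local equilibrium.

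Our results hold for every $\lambda\ge0$ and almost every realization of any stationary ergodic sequence of masses which is bounded away from $0$ and $\infty$. They are:
\begin{itemize}
\item the convergence of the fluctuations out of equilibrium, in the optimal range of Sobolev spaces (Theorem \ref{th:fluct});
\item the hydrodynamic limit, and local equilibrium at every positive time, with no entropy, moment or regularity assumption on the initial state (Theorem \ref{th:hydro});
\item the identification of the diffusion coefficient with the Green--Kubo expression, and its positivity, also when $\lambda=0$ (Proposition \ref{prop:D}).
\end{itemize}
They apply both to the simplified chain analysed in \cite{ES} and to the chain
\begin{equation}\label{eq:pr}
\dot p_k=r_k-r_{k-1},\qquad \dot r_k=\frac{p_{k+1}}{m_{k+1}}-\frac{p_k}{m_k}
\end{equation}
in which only the momenta are flipped.

As in \cite{ES}, the starting point is that the generator preserves the degree of polynomials. Although the sector condition fails, we show that in each degree the semigroup is analytic, uniformly in the volume and in the masses. In degree four, this and a two-dimensional Sobolev inequality show that the dynamics spreads out any initial configuration. This is how large energies are controlled. In degree two, we are led to an elliptic homogenization problem. Local equilibrium then follows from a martingale which runs backwards in time, and whose bracket is controlled by the hydrodynamic limit of the reversed chain.

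Several tools come from earlier work. Splitting the generator along the kernel of the noise is the basis of hypocoercivity \cite{DMS}. Such splittings are used for the Green--Kubo formula in \cite{BO}, and for diffusion in the mean of disordered quantum particles in \cite{Sch,FS}. We use stochastic two-scale convergence in the spirit of \cite{ZP}, a corrected test function as in \cite{JL}, and the second conserved quantity of \cite{BHO}. Conditioning on the noise to get moment bounds goes back, for Gaussian data, to \cite{B12}.

Section \ref{sec:model} contains the model and the results. In Section \ref{sec:fluct} we prove Theorem \ref{th:fluct}, admitting Theorem \ref{th:hydro} and some technical statements. Section \ref{sec:smooth} gives the estimates on polynomials, Section \ref{sec:hom} the homogenization, and Section \ref{sec:hydro} the proof of Theorem \ref{th:hydro}. Moment bounds and tightness are in Appendices \ref{app:mom} and \ref{app:tight}.

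\section{The disordered chains and their noises}\label{sec:model}

\subsection{Generator of the dynamics}

Let $\mathbf m=(m_k)_{k\in\Z}$ be stationary and ergodic, with values in a compact subset of $(0,\infty)$. We write $\mathbb E$ for the average over $\mathbf m$, and $E$ for the expectation over the dynamics and the initial state at fixed $\mathbf m$. Let $\T_N=\Z/N\Z=\{0,\dots,N-1\}$ and $\T=\R/\Z$.

A configuration $\omega\in\R^{\T_N}$ moves according to $\dot\omega=A\omega$, where
\[
(A\omega)_x=a_x\omega_{x+1}-a_{x-1}\omega_{x-1}.
\]
We consider two chains.
\begin{itemize}
\item \emph{The simplified chain} of \cite{ES}. Here $a_x=(m_xm_{x+1})^{-1/2}$, with indices modulo $N$. Every $\omega_x$ changes sign at rate $\gamma>0$.
\item \emph{The physical chain} \eqref{eq:pr}. Here $N$ is even, $\omega_{2k}=r_{k-1}$, $\omega_{2k+1}=p_k/\sqrt{m_k}$ and $a_{2k}=a_{2k+1}=m_k^{-1/2}$. Only the odd coordinates change sign, each at rate $\gamma>0$.
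\end{itemize}
In both chains, each pair $\omega_x,\omega_{x+1}$ is also exchanged at rate $\lambda\ge0$.

Each move $\alpha$ of positive rate $c_\alpha\in\{\gamma,\lambda\}$ is a reflection $R_\alpha=I-2\nu_\alpha\nu_\alpha^T$. Its unit normal is $\nu_\alpha=\be_x$ for a flip and $\nu_\alpha=(\be_x-\be_{x+1})/\sqrt2$ for an exchange, where $(\be_x)$ is the canonical basis. We put $u_\alpha=x/N$. The generator is
\[
L=\A+S,\qquad \A f=\ps{A\omega,\nabla f},\qquad Sf=\sum_\alpha c_\alpha(f\circ R_\alpha-f),
\]
and $\omega(t)$ denotes the process generated by $N^2L$. It conserves the energy $|\omega|^2=\sum_x\omega_x^2$.

We call \emph{Case II} the physical chain with $\lambda=0$, and \emph{Case I} all other cases. In Case II the elongation $\sum_{x\text{ even}}\omega_x$ is conserved too. We set
\[
\Lambda=\T_N,\quad\sigma=0\quad\text{in Case I},\qquad\qquad
\Lambda=\{x\text{ odd}\},\quad \sigma=\frac{2}{\gamma\,\mathbb E[m_0]}\quad\text{in Case II}.
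\]
Every $\nu_\alpha$ is supported in $\Lambda$.

\subsection{Energy current and diffusion coefficient}

We identify a symmetric matrix $F$ with the quadratic form $F(\omega)=\ps{\omega,F\omega}$. Its Hilbert--Schmidt norm is $\|F\|$. Then
\[
\A F=FA-AF,\qquad SF=\sum_\alpha c_\alpha(R_\alpha FR_\alpha-F).
\]
Let $d=1$ for the simplified chain and $d=2$ for the physical one. Let $\cH$ be the Hilbert space of symmetric matrices $f(\mathbf m)$ indexed by $\Z$ which satisfy $f_{x+d,y+d}(\mathbf m)=f_{xy}(\tau\mathbf m)$, where $\tau$ is the shift, and have finite norm for
\[
\ps{f,g}_\star=\frac1d\sum_{x=0}^{d-1}\sum_{y\in\Z}\mathbb E[f_{xy}g_{xy}].
\]
The same formulas define bounded operators $\A,S,L$ on $\cH$. The Hamiltonian energy current through $\{x,x+1\}$ is $-2a_x\omega_x\omega_{x+1}$. Its sum over $x$ corresponds to the matrix $b\in\cH$ with $b_{x,x+1}=b_{x+1,x}=-a_x$ and all other entries zero.

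\begin{de}
The diffusion coefficient is
\begin{equation}\label{eq:GK}
D=\lambda+\lim_{z\downarrow0}\ps{b,(z-L)^{-1}b}_\star .
\end{equation}
\end{de}

Proposition \ref{prop:D} shows that the limit exists and that $0<D<\infty$. By Wick's formula, \eqref{eq:GK} is the Green--Kubo formula of \cite[Theorem 2.2]{ES}. Thus $D$ is the coefficient of \cite{ES} in the setting of that paper.

\subsection{Main results}

\begin{de}
Let $\se_0$ be a finite measure on $\T$ and $\rho_0\in L^2(\T)$. A sequence of possibly random configurations is \emph{associated with} $(\se_0,\rho_0)$ if, for every $H\in C(\T)$, in probability,
\begin{equation}\label{eq:assoc}
\frac1N\sum_xH(x/N)\,\omega_x^2\to\int H\,d\se_0,\qquad
\frac2N\sum_{x\notin\Lambda}H(x/N)\,\omega_x\to\int H\rho_0 .
\end{equation}
\end{de}

The hydrodynamic equations, understood in Duhamel's form with data $(\se_0,\rho_0)$, are
\begin{equation}\label{eq:pde}
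\partial_t\rho=\sigma\,\partial_u^2\rho,\qquad
\partial_t\se=D\,\partial_u^2\se+\frac{\sigma-D}2\,\partial_u^2(\rho^2).
\end{equation}
The temperature is $\theta=\se-\rho^2/2$. In Case I we have $\rho=0$, and \eqref{eq:pde} is the heat equation $\partial_t\se=D\partial_u^2\se$.

Write $\bo_t=E\,\omega(t)$ and $\xi_t=\omega(t)-\bo_t$. The fluctuation fields are
\[
\Y^N_t(H)=\frac1{\sqrt N}\sum_xH(x/N)\big(\omega_x^2(t)-E\omega_x^2(t)\big),\qquad
\cR^N_t(G)=\frac2{\sqrt N}\sum_{x\notin\Lambda}G(x/N)\,\xi_t(x).
\]
We view them in the Sobolev space $\mathfrak H_{-k}$ with norm $\|\Y\|_{-k}^2=\sum_{j\in\Z}(1+j^2)^{-k}|\Y(e^{2\pi iju})|^2$. For the fluctuations we make the following assumptions on the initial law.
\begin{itemize}
\item[(F1)] For each $p<\infty$ there is $C_p$ such that, for all $N$, all vectors $v$ and all symmetric $F$,
\[
\|\ps{v,\xi_0}\|_{L^p}\le C_p|v|,\qquad \|F(\xi_0)-EF(\xi_0)\|_{L^p}\le C_p\|F\|.
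\]
\item[(F2)] In Case I, $\sup_{N,x}|\bo_0(x)|<\infty$. In Case II, $\bo_0(x)=\rho_0(x/N)\mathbf 1_{x\notin\Lambda}$ with $\rho_0$ smooth.
\item[(F3)] The finite-dimensional distributions of $(\Y_0^N,\cR^N_0)$ converge to those of some $(\Y_0,\cR_0)$.
\end{itemize}
Condition (F1) holds for independent coordinates with bounded moments of every order \cite{W}. The assumptions therefore cover local Gibbs states with smooth profiles. In Case I they also cover all bounded deterministic configurations.

The limit is the solution of
\begin{equation}\label{eq:spde}
\begin{aligned}
\partial_t\Y&=D\,\partial_u^2\Y+(\sigma-D)\,\partial_u^2(\rho\cR)+\partial_u\big(2\sqrt D\,\theta\,\mathcal W_1+2\rho\sqrt{\sigma\theta}\,\mathcal W_2\big),\\
\partial_t\cR&=\sigma\,\partial_u^2\cR+\partial_u\big(2\sqrt{\sigma\theta}\,\mathcal W_2\big),
\end{aligned}
\end{equation}
where the space-time white noises $\mathcal W_1,\mathcal W_2$ and the pair $(\Y_0,\cR_0)$ are independent. In Case I, $\cR=0$ and $\partial_t\Y=D\partial_u^2\Y+\partial_u(2\sqrt D\,\se\,\mathcal W_1)$.

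Both theorems below hold for $\mathbf m$ in a set of full probability which does not depend on the initial laws.

\begin{theo}[Non-equilibrium fluctuations]\label{th:fluct}
Let $\omega(0)$ be associated with $(\se_0,\rho_0)$ and satisfy (F1)--(F3). For all $T>0$ and $k>1/2$, the pair $(\Y^N,\cR^N)$ converges in law to the solution of \eqref{eq:spde}, in the Skorokhod space of paths from $[0,T]$ to $\mathfrak H_{-k}\times\mathfrak H_{-k}$.
\end{theo}

\begin{theo}[Hydrodynamic limit and local equilibrium]\label{th:hydro}
Let $\omega(0)$ be any sequence associated with $(\se_0,\rho_0)$, and let $t>0$.
\begin{itemize}
\item[(i)] $\omega(t)$ is associated with $(\se(t,u)du,\rho(t,\cdot))$.
\item[(ii)] Let $x_1,\dots,x_j$ be distinct sites, depending on $N$, with $x_i/N\to u_i$. The variables $\omega_{x_i}(t)-\rho(t,u_i)\mathbf 1_{x_i\notin\Lambda}$ converge jointly in law to independent centered Gaussian variables with variances $\theta(t,u_i)$.
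\end{itemize}
\end{theo}

\begin{rem}
Take the simplified chain with $\lambda>0$ and i.i.d.\ masses, start from the Gibbs measure at temperature $\beta^{-1}$, and average over $\mathbf m$. Theorem \ref{th:fluct} then gives \cite[Theorem 2.1]{ES}, which is stated for $k>5/2$. The range $k>1/2$ is optimal, since white noise does not belong to $\mathfrak H_{-1/2}$. Theorem \ref{th:hydro} contains the conjecture made in the introduction of \cite{ES}. It even allows all the energy to sit initially on one site.
\end{rem}

\begin{rem}
The condition $\gamma>0$ cannot be dropped, since energy transport is then not diffusive for equal masses \cite{BGJ}. The fields are centered at their quenched means. We do not estimate the rate at which these means approach the solution of \eqref{eq:pde}.
\end{rem}

\subsection{Notations and basic identities}

We fix $T$. Constants $C,c>0$ do not depend on $N$, and $o(1)$ refers to $N\to\infty$. We write $\|F\|_N=N^{-1/2}\|F\|$, with inner product $\ps{\cdot,\cdot}_N$, and $\|F\|_\op$ for the operator norm. For a function $H$ on $\T$, $[H]$ is the diagonal matrix with entries $H(x/N)$, and $H^\bullet$ is the vector $H(x/N)\mathbf 1_{x\notin\Lambda}$. We write $Q_t=e^{tD\partial_u^2}$, and $\psi^\Lambda$ for the restriction of a vector to $\Lambda$.

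\subsubsection{The random flow}
We have $\omega(t)=U_{s,t}\,\omega(s)$, where $U_{s,t}$ is an orthogonal matrix depending only on the clocks in $(s,t]$. Put $U_t=U_{0,t}$ and $P_t=e^{tN^2L}$. Then $P_tF=E[U_t^TFU_t]$, so $P_t$ contracts $\|\cdot\|$ and $\|\cdot\|_\op$. Also
\[
\bar U_t:=EU_t=e^{tN^2\bar A},\qquad \bar A=A-2\sum_\alpha c_\alpha\nu_\alpha\nu_\alpha^T,\qquad \ps{\psi,\bar A\psi}\le-c|\psi^\Lambda|^2 .
\]
In Case I this gives $\|\bar U_t\|_\op\le e^{-cN^2t}$. In both cases it gives an energy estimate. If $-\partial_r\zeta=N^2\bar A^T\zeta+f+Nf'$ with $f'$ supported in $\Lambda$, then
\begin{equation}\label{eq:vec}
\sup_{s\le r\le t}|\zeta_r|^2+N^2\int_s^t|\zeta_r^\Lambda|^2dr\le C|\zeta_t|^2+C\int_s^t\big(|f_r|^2+|f'_r|^2\big)dr .
\end{equation}

The \emph{reversed chain} is obtained by changing $a$ into $-a$. Its flow has the law of $r\mapsto U_{t-r,t}^T$. The sign of $a$ plays no role below, so all statements also hold for the reversed chain.

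\subsubsection{Martingales}
We say that a martingale $\cM$ \emph{has jumps} $J_\alpha$ if its increments are $\sum_\alpha\int J_\alpha\,d\tilde N_\alpha$, where $\tilde N_\alpha$ is the compensated clock of the move $\alpha$. Its bracket is $\ps{\cM}=N^2\int\sum_\alpha c_\alpha J_\alpha^2$. We use two standard facts about its total increment $\Delta\cM$.
\begin{itemize}
\item[(M1)] For $p\ge2$, $\|\Delta\cM\|_{L^p}\le C_p\|\ps\cM\|_{L^{p/2}}^{1/2}+C_p\big(N^2\int\sum_\alpha c_\alpha E|J_\alpha|^p\big)^{1/p}$ \cite[Theorem 4.4.23]{App}.
\item[(M2)] If $\ps\cM$ tends in probability to a constant $s^2$, and $N^2\int\sum_\alpha c_\alpha EJ_\alpha^4\to0$, then $\Delta\cM$ tends in law to $\mathcal N(0,s^2)$ \cite[Section VIII.3]{JS}. Applying this conditionally shows that $\Delta\cM$ is asymptotically independent of the initial $\sigma$-field.
\end{itemize}

Fix vectors $v,\psi$ and put $v_s=U_{s,t}^Tv$. The variable $\ps{v_s,\bar U_s\psi}$ is the expectation of $\ps{v,U_t\psi}$ given the clocks in $(s,t]$. It is therefore a martingale as $s$ \emph{decreases} from $t$ to $0$, with
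\begin{equation}\label{eq:back}
\Delta\cM=\ps{v,(U_t-\bar U_t)\psi},\qquad J_\alpha=-2\ps{\nu_\alpha,v_s}\ps{\nu_\alpha,\bar U_s\psi}.
\end{equation}

For a symmetric matrix $F$, let $F_\alpha=F\nu_\alpha-F(\nu_\alpha)\nu_\alpha$. This vector is orthogonal to $\nu_\alpha$. Expanding $R_\alpha FR_\alpha$ gives
\begin{gather}
F(R_\alpha\omega)-F(\omega)=-4\ps{\nu_\alpha,\omega}\ps{F_\alpha,\omega},\qquad \cD(F):=-\ps{F,LF}=4\sum_\alpha c_\alpha|F_\alpha|^2,\label{eq:jump}\\
LF=\bar A^TF+F\bar A+4\sum_\alpha c_\alpha F(\nu_\alpha)\,\nu_\alpha\nu_\alpha^T.\label{eq:LF}
\end{gather}
Finally we set
\[
\Xi_t(F,g)=F(\xi_t)-EF(\xi_t)+2\ps{g,\xi_t},\qquad \mu(t)=\max_\alpha|\ps{\nu_\alpha,\bo_t}| .
\]

\begin{lem}\label{lem:mart}
Fix $t,F,g$. For $s\le t$ let
\[
F_s=P_{t-s}F,\quad g_s=F_s\bo_s+\bar U^T_{t-s}(g-F\bo_t),\quad \beta_\alpha(s)=\ps{\nu_\alpha,g_s}-F_s(\nu_\alpha)\ps{\nu_\alpha,\bo_s}.
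\]
Then $\cM_s=\Xi_s(F_s,g_s)$ is a martingale with jumps
\begin{equation}\label{eq:J}
J_\alpha=-4\ps{\nu_\alpha,\omega(s)}\big(\ps{F_{s,\alpha},\xi_s}+\beta_\alpha(s)\big).
\end{equation}
Moreover,
\begin{gather}
-\partial_sg_s=N^2\Big(\bar A^Tg_s+4\sum_\alpha c_\alpha F_s(\nu_\alpha)\ps{\nu_\alpha,\bo_s}\nu_\alpha\Big),\label{eq:g}\\
|g_s|^2+N^2\int_s^t\sum_\alpha c_\alpha\big(|F_{r,\alpha}|^2+\beta_\alpha^2\big)dr\le C|g|^2+C\|F\|^2\Big(1+N^2\int_s^t\mu^2\Big).\label{eq:Fg}
\end{gather}
\end{lem}

\begin{proof}
Up to a constant, $\cM_s$ equals $F_s(\omega(s))+2\ps{\bar U^T_{t-s}(g-F\bo_t),\omega(s)}$. This is a martingale, and \eqref{eq:jump} gives its jumps. Equation \eqref{eq:g} follows from \eqref{eq:LF}. We deduce
\[
\partial_s\|F_s\|^2=8N^2\sum_\alpha c_\alpha|F_{s,\alpha}|^2,\qquad
\partial_s|g_s|^2=4N^2\sum_\alpha c_\alpha\big(\beta_\alpha^2-F_s(\nu_\alpha)^2\ps{\nu_\alpha,\bo_s}^2\big).
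\]
Integrate, and use $\sum_\alpha F_s(\nu_\alpha)^2\le C\|F\|^2$.
\end{proof}

\section{Macroscopic fluctuations out of equilibrium}\label{sec:fluct}

\subsection{The main ingredients}

Besides Theorem \ref{th:hydro}, we need four statements. They are proved in Section \ref{sec:hom}, Section \ref{sec:mean}, Appendix \ref{app:mom} and Appendix \ref{app:tight} respectively.

\begin{prop}[Homogenization]\label{prop:hom}
Let $H$ be a trigonometric polynomial and $\Psi_t=P_t[H]-[Q_tH]$.
\begin{itemize}
\item[(i)] $\sup_{t\le T}\|\Psi_t\|_N\to0$.
\item[(ii)] For $\delta>0$, $\Psi_t(v)\to0$ uniformly in $t\in[\delta,T]$ and in unit vectors $v$ supported in $\Lambda$.
\item[(iii)] For $\eps>0$ there are vectors $f_\alpha\perp\nu_\alpha$, independent of $H$ and $t$, with norms and numbers of non-zero entries at most $C_\eps$, such that
\[
\limsup_N\int_0^T\frac1N\sum_\alpha c_\alpha\big|N(P_t[H])_\alpha-(Q_tH)'(u_\alpha)f_\alpha\big|^2dt\le C(H)\,\eps .
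\]
Moreover $\frac4N\sum_\alpha c_\alpha|f_\alpha|^2\delta_{u_\alpha}\to D_\eps\,du$ weakly, with $|D_\eps-D|\le\eps$.
\end{itemize}
\end{prop}

In Case II we define the rescaled mean velocity $V_s(x)=Na_x\bo_s(x)$ for odd $x$.

\begin{lem}[The mean in Case II]\label{lem:mean}
Assume that $|\bo_0|^2\le CN$ and that $\bo_0$ satisfies the second condition in \eqref{eq:assoc}. Locally uniformly in $s>0$,
\[
\max_{x\text{ even}}|\bo_s(x)-\rho(s,x/N)|+\max_{x\text{ odd}}\Big|V_s(x)-\frac\sigma2\rho'(s,x/N)\Big|\to0 .
\]
\end{lem}

\begin{lem}[Moments]\label{lem:mom}
Assume (F1) and (F2). Then $\sup_{t\le T}\mu(t)+N^2\int_0^T\mu^2\le C$, and $|V_t|^2\le CN$ in Case II. For $p<\infty$ and $t\le T$,
\[
\|\Xi_t(F,g)\|_{L^p}\le C_p(\|F\|+|g|).
\]
\end{lem}

\begin{prop}\label{prop:tight}
Under (F1) and (F2), $(\Y^N,\cR^N)$ is tight for every $k>1/2$, and its limit points have continuous paths.
\end{prop}

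\subsection{Proof of Theorem \ref{th:fluct}}

By Proposition \ref{prop:tight} it suffices to identify the finite-dimensional distributions. Fix $t>0$ and trigonometric polynomials $H,G$. Let $H_s=Q_{t-s}H$, and let $G_s$ solve
\[
-\partial_sG_s=\sigma G_s''+(\sigma-D)\rho H_s'',\qquad G_t=G .
\]
The solution of \eqref{eq:spde} is characterized by the identities
\begin{equation}\label{eq:mild}
\Y_t(H)+\cR_t(G)=\Y_0(H_0)+\cR_0(G_0)-\int_0^t\!\!\int_\T\Big(2\sqrt D\,\theta H_s'\,\mathcal W_1+2\sqrt{\sigma\theta}\,(G_s'+\rho H_s')\,\mathcal W_2\Big).
\end{equation}
We apply Lemma \ref{lem:mart} to $F=[H]$ and $g=[H]\bo_t+G^\bullet$. Then $N^{-1/2}\cM_t=\Y^N_t(H)+\cR^N_t(G)$.

\paragraph{Step 1: the linear part.}
Put $\tilde\beta_\alpha=0$ in Case I. In Case II put $\tilde\beta_\alpha=-\frac{\sigma}{2a_x}(G_s'+\rho H_s')(x/N)$ for the flip at $x$. We claim that
\begin{equation}\label{eq:lin}
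\big|g_0-[H_0]\bo_0-G_0^\bullet\big|=o(\sqrt N),\qquad \int_0^t\frac1N\sum_\alpha c_\alpha(N\beta_\alpha-\tilde\beta_\alpha)^2ds\to0 .
\end{equation}

In Case I, $g_s=F_s\bo_s$ and $\beta_\alpha=\ps{F_{s,\alpha},\bo_s}$. Hence
\[
N\sum_\alpha c_\alpha\beta_\alpha^2\le C\big(\|F_s-[H_s]\|_\op^2+N^{-2}\big)N^2e^{-cN^2s},
\]
and \eqref{eq:lin} follows from Proposition \ref{prop:hom}(ii).

In Case II, the function $\sg=G_s+\rho H_s$ solves $-\partial_s\sg=\sigma\sg''-2\sigma(H_s\rho')'$. Let $\bar m_N$ be the average of the $N/2$ masses. Define $\vartheta$ on the even sites of $\T_N$ by $\vartheta_0=0$ and $\vartheta_{x+1}-\vartheta_{x-1}=\frac2N(a_x^{-2}/\bar m_N-1)$. By the ergodic theorem, $\max|\vartheta|\to0$. Set
\[
\tilde g_s(x)=(\sg+\vartheta_x\sg')(x/N)\quad(x\text{ even}),\qquad
\tilde g_s(x)=\frac{\sigma}{Na_x}\Big(H_s\rho'-\frac{\sg'}2\Big)(x/N)\quad(x\text{ odd}).
\]
For odd $x$ we have $N(\tilde g_s(x+1)-\tilde g_s(x-1))=\gamma\sigma a_x^{-2}\sg'+o(1)$. Inserting $\tilde g$ in \eqref{eq:g}, we find that $\zeta=g-\tilde g$ solves the equation preceding \eqref{eq:vec}, with $f=o(1)$ uniformly and
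\[
f'_s(x)=\frac{4\gamma}{a_x}\Big((F_s)_{xx}V_s(x)-\frac\sigma2(H_s\rho')(x/N)\Big)+o(1),\qquad x\text{ odd}.
\]
Proposition \ref{prop:hom}(i), Lemma \ref{lem:mean} and the bound $|V_s|^2\le CN$ give $\int_0^t|f'_s|^2ds=o(N)$ and $|\zeta_t|^2=o(N)$. Thus \eqref{eq:vec} gives $|\zeta_0|^2+N^2\int_0^t|\zeta_s^\Lambda|^2ds=o(N)$. Since $N\beta_\alpha=Ng_s(x)-(F_s)_{xx}V_s(x)/a_x$, this proves \eqref{eq:lin}.

\paragraph{Step 2: the initial term.}
By (F1), \eqref{eq:lin} and Proposition \ref{prop:hom}(i),
\[
N^{-1/2}\cM_0-\Y^N_0(H_0)-\cR^N_0(G_0)\to0\quad\text{in }L^2 .
\]

\paragraph{Step 3: the noise.}
Let $\cM^\eps$ be the martingale started at $0$ with jumps
\[
J^\eps_\alpha=-4N^{-3/2}\ps{\nu_\alpha,\omega(s)}\big(H_s'(u_\alpha)\ps{f_\alpha,\xi_s}+\tilde\beta_\alpha\big).
\]
Lemma \ref{lem:mom} gives $\|\ps{v,\xi_s}\|_{L^p}\le C_p|v|$ and $\|\ps{\nu_\alpha,\omega(s)}\|_{L^p}\le C_p$. With \eqref{eq:J}, \eqref{eq:lin} and Proposition \ref{prop:hom}(iii), we get
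\[
\limsup_NE\big(N^{-1/2}(\cM_t-\cM_0)-\cM^\eps_t\big)^2\le C\eps .
\]

Fix $s>0$. Each variable $N^3(J_\alpha^\eps)^2$ is a polynomial in boundedly many coordinates and has bounded moments of all orders. By Theorem \ref{th:hydro}(ii), their means and covariances are asymptotically those obtained when the $\xi_s(x)$ are independent with laws $\mathcal N(0,\theta(s,x/N))$. This is uniform in the sites, because that theorem allows arbitrary sequences of sites. For $|u_\alpha-u_{\alpha'}|>C_\eps/N$ the coordinates involved are disjoint, since $f_\alpha$ is constructed in Section \ref{sec:proofhom} with support near $\alpha$. As $f_\alpha\perp\nu_\alpha$, the mean is
\[
16\big(\theta^2H_s'^2|f_\alpha|^2+\theta\tilde\beta_\alpha^2\big)+o(1).
\]
Hence the spatial average converges in $L^2$. Integrating in $s$, and using $\gamma\sigma\mathbb E[m_0]=2$ in Case II, we obtain
\[
\ps{\cM^\eps}\to\int_0^t\!\!\int_\T\Big(4D_\eps\theta^2H_s'^2+4\sigma\theta(G_s'+\rho H_s')^2\Big)du\,ds .
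\]
Also $N^2\int\sum_\alpha c_\alpha E(J^\eps_\alpha)^4=O(N^{-3})$. We apply (M2) and let $\eps\to0$. With Step 2 and (F3), this gives the law in \eqref{eq:mild}.

For a linear combination of the fields at times $t_1,\dots,t_j$, we add the corresponding martingales, each stopped at its terminal time. The approximations above are linear, so the same computation applies with $\sum_i(H^i_s,G^i_s)\mathbf 1_{s\le t_i}$ in place of $(H_s,G_s)$. \qed

\section{A substitute for the sector condition}\label{sec:smooth}

Except in the proof of Lemma \ref{lem:mean}, this section uses only the bounds on the masses.

\subsection{Smoothing on homogeneous polynomials}

For $n\in\{1,2,4\}$, let $\cP_n$ be the space of homogeneous polynomials of degree $n$. We write $K(\omega)=\ps{K,\omega^{\otimes n}}$ with $K$ a symmetric tensor, and use the Euclidean norm of that tensor. Distinct monomials are orthogonal and have norms of order one. Orthogonal changes of variables are isometries. Hence $\A$ is antisymmetric, $S$ is symmetric, and
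\[
\cD(K):=-\ps{K,LK}=\frac12\sum_\alpha c_\alpha\|K\circ R_\alpha-K\|^2 .
\]
We have $\|\A\|\le n\|A\|_\op$. Also $\|S\|\le C$, because each monomial is affected by at most $3n$ moves.

Let $\Pi$ be the orthogonal projection on the polynomials which are even in each $\omega_x$, $x\in\Lambda$, and let $\Pi^\perp=1-\Pi$. Then $\Pi$ commutes with $S$, and
\begin{equation}\label{eq:gap}
\cD(K)\ge c\|\Pi^\perp K\|^2 .
\end{equation}
This is immediate if every site of $\Lambda$ is flipped. For the physical chain with $\lambda>0$, write the flip of an even site as the product of an exchange, the flip of its neighbour, and the same exchange.

Let $X_x=\omega_{x+1}\partial_x-\omega_x\partial_{x+1}$. For $x\in\Lambda$, put $Z_x=X_x$ in Case I and $Z_x=X_{x-1}+X_x$ in Case II. Then $\A=\sum_{x\in\Lambda}a_xZ_x$. Among the variables of $\Lambda$, the polynomial $Z_x\Pi K$ is odd in $\omega_x$ and $\omega_{x+1}$ in Case I, odd in $\omega_x$ in Case II, and even in the others. So the operator $B=\A\Pi$ satisfies
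\begin{equation}\label{eq:B}
\Pi B=0,\qquad \|BK\|^2=\sum_{x\in\Lambda}a_x^2\|Z_x\Pi K\|^2 .
\end{equation}
We define $\cE(K)=\|\Pi^\perp K\|^2+\|BK\|^2$.

\begin{prop}\label{prop:smooth}
For $K\in\cP_n$ and $t>0$,
\[
\|LP_tK\|\le\frac{C\|K\|}{N^2t},\qquad \cE(P_tK)\le\frac{C\|K\|^2}{N^2t}.
\]
\end{prop}

\begin{proof}
We first show that, on the complexified space,
\begin{equation}\label{eq:res}
\|(z-L)^{-1}\|\le C/|z|\qquad\text{for }\operatorname{Re}z>0 .
\end{equation}
We may assume $|z|\le2\|L\|$. Let $K'=(z-L)K$, so that
\[
\ps{K,K'}=z\|K\|^2+\cD(K)-\ps{K,\A K}.
\]
The real part gives $c\|\Pi^\perp K\|^2\le\cD(K)\le\|K\|\|K'\|$. Applying $\Pi^\perp$ to the equation gives $BK=z\Pi^\perp K-\Pi^\perp L\Pi^\perp K-\Pi^\perp K'$. Thus $\|BK\|\le C\|\Pi^\perp K\|+\|K'\|$. As $\Pi\A\Pi=0$,
\[
|\ps{K,\A K}|\le2\|\Pi^\perp K\|\|BK\|+C\|\Pi^\perp K\|^2\le C\|K\|\|K'\| .
\]
Therefore $|z|\|K\|^2\le C\|K\|\|K'\|$, which is \eqref{eq:res}.

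A Neumann series extends \eqref{eq:res} to a sector $|\arg z|\le\pi/2+c$. Cauchy's formula on its boundary gives $\|Le^{\tau L}\|\le C/\tau$, which is the first claim. For the second, use \eqref{eq:gap} and $BK=\Pi^\perp LK-\Pi^\perp L\Pi^\perp K$ to get
\[
\cE(K)\le C\big(\cD(K)+\|LK\|^2\big)\le C\|K\|\|LK\|,
\]
and apply this to $P_tK$.
\end{proof}

\subsection{Sobolev inequalities}

In degree two, $\Pi$ keeps the diagonal and the entries with both indices outside $\Lambda$. In Case I, $(BF)_{x,x+1}=a_x(F_{xx}-F_{x+1,x+1})$. In Case II, for $x$ even and $y$ odd,
\begin{equation}\label{eq:B2}
(BF)_{xy}=a_y(F_{x,y-1}-F_{x,y+1})-A_{xy}F_{yy}.
\end{equation}

\begin{lem}\label{lem:sob}
Let $v$ be a unit vector supported in $\Lambda$.
\begin{itemize}
\item[(i)] For $F\in\cP_2$, $F(v)^2\le C\|F\|\,\cE(F)^{1/2}+C\|F\|^2/N$.
\item[(ii)] For $K\in\cP_4$, $K(v)^2\le C\,\cE(K)\log N+C\|K\|^2/N^2$.
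\item[(iii)] If $\|F\|_\op\le C$ and $\cE(F)\le C/N$, then for $x\ne y$,
\[
|F_{xy}|\le C'N^{-1/4},\qquad |F_{xx}-F_{yy}|\le C'\big(|x-y|/N\big)^{1/2}+C'N^{-1/4}.
\]
\end{itemize}
\end{lem}

\begin{proof}
Let $x^+$ be the site following $x$ in $\Lambda$, and $Y_x=\omega_{x^+}\partial_x-\omega_x\partial_{x^+}$. In Case I, $Y_x=Z_x$. In Case II, $Y_x=-[Z_x,Z_{x+2}]$. The $Z_x$ are bounded, so \eqref{eq:B} gives $\sum_x\|Y_x\Pi K\|^2\le C\cE(K)$ in both cases.

Set the variables outside $\Lambda$ to zero. This is an orthogonal projection which commutes with the $Y_x$. It turns $\Pi F$ into $\sum_x\varphi_x\omega_x^2$, and $\Pi K$ into $\sum_{x,y}\varphi_{xy}\omega_x^2\omega_y^2$ with $\varphi$ symmetric. Their images under $Y_x$ are
\[
2(\varphi_x-\varphi_{x^+})\,\omega_x\omega_{x^+},\qquad 4\,\omega_x\omega_{x^+}\sum_y(\varphi_{xy}-\varphi_{x^+y})\,\omega_y^2 .
\]
So the discrete gradient of $\varphi$, on the torus $\Lambda$ or $\Lambda^2$, satisfies $|\nabla\varphi|^2\le C\cE$. Moreover $|K(v)|\le\max|\varphi|+\|\Pi^\perp K\|$ and $|\varphi|\le C\|K\|$, and likewise for $F$. Now (i) and (ii) follow from the discrete Sobolev inequalities in dimensions one and two:
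\begin{equation}\label{eq:sob}
\max\varphi^2\le C|\varphi||\nabla\varphi|+\frac CN|\varphi|^2,\qquad
\max\varphi^2\le C|\nabla\varphi|^2\log N+\frac C{N^2}|\varphi|^2 .
\end{equation}

For (iii), the entries of $\Pi^\perp F$ are $O(N^{-1/2})$. The bound $|\nabla\varphi|^2\le C/N$ handles the diagonal on $\Lambda$. This settles Case I. In Case II, fix $x$ even. The sequence $F_{x,x+2},F_{x,x+4},\dots,F_{x,x-2}$ has norm at most $C$, and by \eqref{eq:B2} its gradient has norm $O(N^{-1/2})$. Its terms are thus $O(N^{-1/4})$ by \eqref{eq:sob}. Finally, \eqref{eq:B2} with $y=x+1$ gives $F_{xx}-F_{x+1,x+1}=O(N^{-1/4})$.
\end{proof}

\subsection{The mean configuration}\label{sec:mean}

\begin{lem}\label{lem:linear}
Let $\psi_s=\bar U_s\psi$ with $|\psi|=1$. Then $4N^2\int_0^\infty\sum_\alpha c_\alpha\ps{\nu_\alpha,\psi_s}^2ds\le1$, and for $0<s\le T$,
\[
|\psi_s^\Lambda|^2\le\frac C{N^2s},\qquad|\partial_s\psi_s|\le\frac Cs,\qquad\max_{x\in\Lambda}\psi_s(x)^2\le\frac C{(1+N^2s)^{3/2}} .
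\]
\end{lem}

\begin{proof}
The first bound follows by differentiating $|\psi_s|^2$. The next two are Proposition \ref{prop:smooth} in degree one, for the reversed chain. The last is clear in Case I. In Case II, the increments of $a_x\psi_s(x)$ along $\Lambda$ are the even coordinates of $N^{-2}\partial_s\psi_s$, and we apply \eqref{eq:sob}.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:mean}]
The equation $\partial_s\bo=N^2\bar A\bo$ reads
\begin{equation}\label{eq:wave}
\begin{aligned}
\partial_s\bo(x)&=N\big(V(x+1)-V(x-1)\big)&&(x\text{ even}),\\
N\big(\bo(x+1)-\bo(x-1)\big)&=a_x^{-2}\big(2\gamma V(x)+N^{-2}\partial_sV(x)\big)&&(x\text{ odd}).
\end{aligned}
\end{equation}
Apply Lemma \ref{lem:linear} to $\bo$, and to the solution $\partial_s\bo$ from time $s/2$. This bounds $|V_s|$, $|\partial_s\bo_s|$ and $|\partial_sV_s|$ by $C\sqrt N$ times $s^{-1/2}$, $s^{-1}$ and $s^{-3/2}$ respectively.

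By \eqref{eq:wave}, the linear interpolations of $\bo$ on the even sites and of $V$ on the odd sites are then bounded in $H^1(\T)$ and Lipschitz in time with values in $L^2(\T)$, locally in $s>0$. Along subsequences they converge locally uniformly to some $\tilde\rho$ and $\tilde V$. By \eqref{eq:wave} and the ergodic theorem, $\partial_s\tilde\rho=2\tilde V'$ and $\tilde\rho'=\gamma\mathbb E[m_0]\tilde V$.

So $\tilde\rho$ solves the first equation in \eqref{eq:pde} and is bounded in $L^2(\T)$. It tends weakly to $\rho_0$ as $s\to0$, because $\int_0^s|V_r|dr\le C\sqrt{Ns}$. Hence $\tilde\rho=\rho$ and $\tilde V=\sigma\rho'/2$.
\end{proof}

\subsection{Spreading of the energy}

\begin{prop}\label{prop:spread}
Let $\ell_2=1$ and $\ell_4=\sqrt{\log N}$. For all unit vectors $v,\psi$, all $0<t\le T$ and $n\in\{2,4\}$,
\[
\big\|\ps{v,(U_t-\bar U_t)\psi}\big\|_{L^n}^2\le\frac{C\ell_n}{N\sqrt t}.
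\]
\end{prop}

\begin{proof}
Suppose first that $v$ and $\psi$ are supported in $\Lambda$. By Lemma \ref{lem:sob} and Proposition \ref{prop:smooth},
\[
\big\|E(U_t\psi)^{\otimes n}\big\|^2=\sup_{\|K\|=1}(P_tK)(\psi)^2\le C\Big(\frac{\ell_n}{N\sqrt t}\Big)^{n/2}.
\]
The same holds for the reversed chain. By independence,
\begin{equation}\label{eq:LL}
E\ps{v,U_t\psi}^n=\big\langle E(U_{t/2,t}^Tv)^{\otimes n},E(U_{t/2}\psi)^{\otimes n}\big\rangle\le C\Big(\frac{\ell_n}{N\sqrt t}\Big)^{n/2}.
\end{equation}
This settles Case I.

In Case II we claim that, for all unit vectors $v,\psi$,
\begin{equation}\label{eq:duh}
\big\|\ps{v,(U_t-\bar U_t)\psi}\big\|_{L^n}^2\le\frac C{N\sqrt t}+C\sup_{x\in\Lambda,\ t/2\le r\le t}\|\ps{v,U_r\be_x}\|_{L^n}^2 .
\end{equation}
We may assume $N^2t\ge1$. Apply (M1) to the martingale \eqref{eq:back}, whose jumps are $-2v_s(x)\psi_s(x)$. On $[t/2,t]$, the bounds $|v_s|=1$ and $\psi_s(x)^2\le C(N^2t)^{-3/2}$ give the first term. On $[0,t/2]$, use Minkowski's inequality, $|\psi_s(x)|\le1$ and $4\gamma N^2\int|\psi_s^\Lambda|^2ds\le1$. Since $v_s(x)$ has the law of $\ps{v,U_{t-s}\be_x}$, this gives the second term.

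Now apply \eqref{eq:duh} to the reversed chain, with $(\be_x,v)$ in place of $(v,\psi)$. The supremum then involves two vectors supported in $\Lambda$, so \eqref{eq:LL} bounds it. Also $\ps{v,\bar U_r\be_x}^2\le C(1+N^2r)^{-3/2}$ by Lemma \ref{lem:linear}. We obtain $\|\ps{v,U_r\be_x}\|_{L^n}^2\le C\ell_n/(N\sqrt r)$, which we insert in \eqref{eq:duh}.
\end{proof}

\section{Diffusion coefficient and homogenization}\label{sec:hom}

\subsection{The corrector and the Green--Kubo formula}

For $\phi\in C(\T)$ and $f\in\cH$, let $[\phi f]$ be the matrix with entries $\frac12(\phi(x/N)+\phi(y/N))f_{xy}$, $0\le x,y<N$. Let $W$ multiply the entries $(x,x+1)$ and $(x+1,x)$ by $1/(2a_x^2)$, and erase the other entries. For $f,g\in\cH$, almost surely, for all $\phi,\chi\in C(\T)$ and $O\in\{\A,S,\Pi,W\}$,
\begin{equation}\label{eq:birk}
\ps{[\phi f],[\chi g]}_N\to\ps{f,g}_\star\int\phi\chi,\qquad \big\|O[\phi f]-[\phi\,Of]\big\|_N\to0 .
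\end{equation}
Indeed, for bounded matrices of finite range this follows from the ergodic theorem and uniform continuity. The periodic boundary condition affects only boundedly many entries. The general case follows by truncation, applying the ergodic theorem to the squared norms of the rows of the remainder.

In particular, the symmetry properties of $\A$ and $S$ and the bound \eqref{eq:gap} carry over to $\cH$. Both on $\cP_2$ and on $\cH$, the decomposition along $\Pi$ and $\Pi^\perp$ gives
\begin{equation}\label{eq:block}
L=\begin{pmatrix}-\lambda B^*WB&-B^*\\ B&-\sK\end{pmatrix},\qquad \sK=-\Pi^\perp L\Pi^\perp .
\end{equation}
The upper left block is zero in Case II. In Case I it is $\lambda$ times the discrete Laplacian on the diagonal. By \eqref{eq:gap}, $\sK$ is bounded and coercive. From now on we view $B$ as a map from the range of $\Pi$ to that of $\Pi^\perp$.

\begin{lem}\label{lem:ker}
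On $\cH$, $\ker B=\R I$. The matrix $\sw=Wb$ satisfies $\ps{\sw,b}_\star=1$ and $B^*\sw=0$. The last identity also holds for the matrix defined by the same formula on $\T_N$.
\end{lem}

\begin{proof}
Let $f=\Pi f$ and $Bf=0$. In Case II, \eqref{eq:B2} shows that $f_{x,x+2}=f_{x,x+4}=\cdots$ for even $x$. These entries vanish because rows are square summable. So in both cases $f$ is diagonal, and then $Bf=0$ says that $f_{xx}$ does not depend on $x$. By ergodicity it is a constant.

We have $\sw_{x,x+1}=-1/(2a_x)$, which gives $\ps{\sw,b}_\star=1$. Up to symmetry, the only non-zero entries of $\A\sw$ are
\[
(\A\sw)_{x,x+2}=\frac12\Big(\frac{a_x}{a_{x+1}}-\frac{a_{x+1}}{a_x}\Big).
\]
In Case II they vanish for even $x$. Hence $B^*\sw=-\Pi\A\sw=0$ in both cases.
\end{proof}

\begin{prop}\label{prop:D}
There is a unique pair $\sfq,\sv\in\Pi^\perp\cH$ such that
\begin{equation}\label{eq:cell}
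\sfq-b\in\overline{\operatorname{Ran}B},\qquad \sK\sv=\sfq,\qquad B^*(\sv+\lambda W\sfq)=0 .
\end{equation}
The limit \eqref{eq:GK} exists, and
\begin{equation}\label{eq:D}
D=\ps{\sv+\lambda W\sfq,b}_\star=\ps{\sv,\sK\sv}_\star+\lambda\ps{\sfq,W\sfq}_\star\in(0,\infty).
\end{equation}
\end{prop}

\begin{proof}
The operator $\sK^{-1}+\lambda W$ is bounded and coercive. So the Lax--Milgram lemma on $\overline{\operatorname{Ran}B}$ gives existence and uniqueness. The two expressions in \eqref{eq:D} agree, because $\sfq-b\perp\ker B^*$. For the same reason $\ps{\sfq,\sw}_\star=1$. Thus $\sv\ne0$, and their common value is positive. It equals $\lambda+\ps{\sv,b}_\star$.

Write $(z-L)^{-1}b=\sh_z+\sv_z$ along $\Pi$ and $\Pi^\perp$, and put $\sfq_z=b+B\sh_z$. By \eqref{eq:block} and $B^*Wb=0$,
\[
z\sh_z+B^*(\sv_z+\lambda W\sfq_z)=0,\qquad(z+\sK)\sv_z=\sfq_z .
\]
Moreover $z\|\sh_z\|_\star^2+c\|\sv_z\|_\star^2\le\ps{b,\sv_z}_\star$. Hence $\sv_z$ and $\sfq_z$ stay bounded and $z\sh_z\to0$. Every weak limit point solves \eqref{eq:cell}, so $\ps{b,(z-L)^{-1}b}_\star\to\ps{b,\sv}_\star$.
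\end{proof}

We now fix the disorder. Choose a countable dense $\mathbb Q$-subspace $\cH_0\subset\cH$ which contains $I,b,\sfq,\sv$ and a dense subset of $\ker B^*$. Take it stable under $\A,S,\Pi,W$, under $g\mapsto bg+gb$, and under truncations of range and size at integer levels. We take any $\mathbf m$ for which \eqref{eq:birk} holds on $\cH_0$ and the averages of the masses converge to $\mathbb E[m_0]$.

\subsection{Convergence of the resolvent}

\begin{lem}\label{lem:resolvent}
Let $G$ be smooth, $h=(1-D\partial_u^2)^{-1}G$ and $F_N=(1-N^2L)^{-1}[G]$. Put $\sh_N=\Pi F_N$, $\sv_N=N\Pi^\perp F_N$ and $\sfq_N=NB\sh_N$. Then
\[
\|\sh_N-[h]\|_N+\|\sv_N-[h'\sv]\|_N+\|\sfq_N-[h'\sfq]\|_N\to0 .
\]
\end{lem}

\begin{proof}
By \eqref{eq:block},
\begin{equation}\label{eq:sys}
\sh_N+NB^*(\sv_N+\lambda W\sfq_N)=[G],\qquad(N^{-2}+\sK)\sv_N=\sfq_N .
\end{equation}
Testing the first equation with $\sh_N$ gives
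\begin{equation}\label{eq:en}
\|\sh_N\|_N^2+\ps{\sv_N,\sK\sv_N}_N+\lambda\ps{\sfq_N,W\sfq_N}_N\le\ps{\sh_N,[G]}_N .
\end{equation}
So the three sequences are bounded for $\|\cdot\|_N$.

\emph{Weak limits.} By \eqref{eq:birk}, a diagonal extraction and the Riesz theorem, along a subsequence there is $\sh_\infty\in L^2(\T;\cH)$ such that
\[
\ps{\sh_N,[\phi f]}_N\to\int\phi\,\ps{\sh_\infty,f}_\star\qquad\text{for all }\phi\in C(\T),\ f\in\cH_0 .
\]
We define $\sv_\infty$ and $\sfq_\infty$ in the same way. By \eqref{eq:birk}, these limits commute with $\A,S,\Pi,W$. Hence $\sK\sv_\infty=\sfq_\infty$. Since $B\sh_N=\sfq_N/N$, also $B\sh_\infty=0$. By Lemma \ref{lem:ker}, $\sh_\infty=\tilde hI$ for some $\tilde h\in L^2(\T)$.

\emph{The gradient.} Take $g\in\cH_0\cap\ker B^*$ and $\phi\in C_c^\infty(0,1)$, and put $\Phi=[\phi]$. The matrix $\Phi g\Phi$ does not feel the boundary condition. The map $\A$ is a derivation, $\Pi$ acts entrywise, and $\Pi\A g=0$. Therefore
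\[
-NB^*(\Phi g\Phi)=\Pi\big((N\A\Phi)g\Phi+\Phi g(N\A\Phi)\big).
\]
The entries of $N\A\Phi$ are $b_{xy}(\phi'(x/N)+O(1/N))$. Truncating $g$ as in \eqref{eq:birk}, we see that the right side is $[\phi\phi'\,\Pi(bg+gb)]+o(1)$, and that $\Phi g\Phi=[\phi^2g]+o(1)$, for $\|\cdot\|_N$. Passing to the limit in $\ps{\sfq_N,\Phi g\Phi}_N=\ps{\sh_N,NB^*(\Phi g\Phi)}_N$ gives
\begin{equation}\label{eq:grad}
\int\phi^2\ps{\sfq_\infty,g}_\star=-\ps{b,g}_\star\int\tilde h\,(\phi^2)' .
\end{equation}
By polarization, $\phi^2$ can be replaced by any test function.

For $g=\sw$ we may use the periodic matrix of Lemma \ref{lem:ker}, and \eqref{eq:grad} then holds for all $\phi\in C^\infty(\T)$. As $\ps{b,\sw}_\star=1$, this shows that $\tilde h\in H^1(\T)$. For general $g$, \eqref{eq:grad} now says that $\sfq_\infty-\tilde h'b\perp\ker B^*$ almost everywhere.

\emph{The limit equation.} Dividing the first equation in \eqref{eq:sys} by $N$ gives $B^*(\sv_\infty+\lambda W\sfq_\infty)=0$. By uniqueness in \eqref{eq:cell}, $(\sfq_\infty,\sv_\infty)=\tilde h'(\sfq,\sv)$. Now test the same equation with $[\phi]$, for $\phi\in C^\infty(\T)$. Since $NB[\phi]=[\phi'b]+o(1)$, \eqref{eq:D} gives
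\[
\int\tilde h\phi+D\int\tilde h'\phi'=\int G\phi .
\]
Hence $\tilde h=h$, and no extraction was needed.

\emph{Strong convergence.} The right side of \eqref{eq:en} tends to $\int Gh=\int h^2+D\int h'^2$. By \eqref{eq:D}, this is also the limit of the quadratic form on the left side, evaluated at $([h],[h'\sv],[h'\sfq])$. Expanding the form at the difference, and using the weak limits for the cross terms, we see that it tends to zero. Coercivity gives the claim for $\sh_N$ and $\sv_N$. The second equation in \eqref{eq:sys} then gives it for $\sfq_N$.
\end{proof}

\subsection{Proof of Proposition \ref{prop:hom}}\label{sec:proofhom}

By linearity we may assume $DH''=-\kappa H$ with $\kappa\ge0$. Take $G=(1+\kappa)H$ in Lemma \ref{lem:resolvent}. Then $h=H$, and $N^2LF_N=F_N-[G]=-\kappa F_N+o(1)$ for $\|\cdot\|_N$. Thus $\Theta_t=P_t[H]-e^{-\kappa t}F_N$ satisfies $\Theta_0=o(1)$ and $\partial_t\Theta=N^2L\Theta+o(1)$. The energy estimate gives
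\begin{equation}\label{eq:Theta}
\sup_{t\le T}\|\Theta_t\|_N^2+N\int_0^T\cD(\Theta_t)\,dt\to0 .
\end{equation}
This proves (i). By Proposition \ref{prop:smooth}, $\cE(\Psi_t)\le C_\delta/N$ for $t\in[\delta,T]$. So (ii) follows from (i) and Lemma \ref{lem:sob}(i).

For (iii), \eqref{eq:Theta} and \eqref{eq:jump} allow us to replace $P_t[H]$ by $e^{-\kappa t}F_N$. For a flip, $N(F_N)_\alpha=(\sv_N)_\alpha$. For the exchange at $\{x,x+1\}$,
\[
N(F_N)_\alpha=(\sv_N)_\alpha+\frac{(\sfq_N)_{x,x+1}}{2\sqrt2\,a_x}(\be_x+\be_{x+1}),
\]
and the two terms are orthogonal to each other and to $\nu_\alpha$. Define $f_\alpha$ by the same formulas, with $(\sv_N,\sfq_N)$ replaced by bounded truncations $(\sv^\eps,\sfq^\eps)$ of $(\sv,\sfq)$ of finite range. Put $f_\alpha=0$ when $\alpha$ is within that range of the boundary. Then $f_\alpha$ is supported within a bounded distance of $\alpha$.

The first claim in (iii) follows from Lemma \ref{lem:resolvent} if the truncations are close enough. The second follows from \eqref{eq:birk}, with $D_\eps=\ps{\sv^\eps,\sK\sv^\eps}_\star+\lambda\ps{\sfq^\eps,W\sfq^\eps}_\star$, and from \eqref{eq:D}. \qed

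\section{Hydrodynamic limit and local equilibrium}\label{sec:hydro}

Along a subsequence, the convergence in \eqref{eq:assoc} can be made almost sure. By conditioning, it is thus enough to prove Theorem \ref{th:hydro} for deterministic $\omega(0)$, and then $|\omega(0)|^2\le CN$. For the same reason, limits proved below for deterministic data hold in probability for random data associated with a profile. We will use this to restart the chain at a positive time.

By Lemma \ref{lem:linear} and Proposition \ref{prop:spread}, for $s\in[\delta,T]$ and every vector $v$,
\begin{equation}\label{eq:apriori}
\mu(s)\le C_\delta/N,\qquad E\ps{v,\xi_s}^2\le C_\delta|v|^2,\qquad E\ps{v,\xi_s}^4\le C_\delta|v|^4\log N .
\end{equation}
Apply Lemma \ref{lem:mart} with $g=F\bo_t$ on $[\delta,t]$. By \eqref{eq:apriori}, $EJ_\alpha^2\le C_\delta(|F_{s,\alpha}|^2+\beta_\alpha^2)\log N$. Hence \eqref{eq:Fg} gives, for every symmetric $F$,
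\begin{equation}\label{eq:cond}
\big\|F(\omega(t))-(P_{t-\delta}F)(\omega(\delta))\big\|_{L^2}\le C_\delta\sqrt{\log N}\,\big(\|F\|+|F\bo_t|\big).
\end{equation}

\subsection{Proof of Theorem \ref{th:hydro}(i)}

The claim on the elongation follows from Lemma \ref{lem:mean} and \eqref{eq:apriori}. For the energy, it suffices to take a trigonometric polynomial $H$.

\paragraph{The mean.}
Write $H_s=Q_{t-s}H$ and $\psi_s=\bar U_s\psi$. We claim that, uniformly in $\psi$ and locally uniformly in $t>0$,
\begin{equation}\label{eq:meanen}
(P_t[H])(\psi)=[Q_tH](\psi)+\mathcal I_t(\psi)+o(1)|\psi|^2 .
\end{equation}
Here $\mathcal I_t=0$ in Case I, and in Case II
\[
\mathcal I_t(\psi)=\int_0^t\Big(N^2(\A[H_s])(\psi_s)-D[H_s''](\psi_s)\Big)ds .
\]
In Case I this is Proposition \ref{prop:hom}(ii). In Case II, differentiate $(P_{t-s}[H]-[H_s])(\psi_s)$ in $s$ using \eqref{eq:LF}. This shows that the error in \eqref{eq:meanen} equals
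\[
4\gamma N^2\int_0^t\sum_{x\in\Lambda}\big(P_{t-s}[H]-[H_s]\big)_{xx}\,\psi_s(x)^2\,ds .
\]
By Proposition \ref{prop:hom}(ii) and Lemma \ref{lem:linear}, the part $s\le t-\delta$ is $o(1)|\psi|^2$. The rest is at most $C|\psi|^2\delta/(t-\delta)$. This proves \eqref{eq:meanen}.

The integrand of $\mathcal I_t$ is bounded by $CN|\psi_s^\Lambda||\psi|+C|\psi|^2\le Cs^{-1/2}|\psi|^2$. By Lemma \ref{lem:mean} and dominated convergence,
\[
\frac1N\mathcal I_t(\omega(0))\to\int_0^t\!\!\int_\T\Big(-\sigma H_s'\rho\rho'-\frac D2H_s''\rho^2\Big)=\frac{\sigma-D}2\int_0^t\!\!\int_\T H_s''\rho^2 .
\]
So in both cases $\frac1NE[H](\omega(t))\to\int H\se(t,\cdot)$, locally uniformly in $t>0$.

\paragraph{Short times.}
The same bound and \eqref{eq:meanen} give $\limsup_N\|P_\delta[H]-[H]\|_\op\le C\|H\|_{C^2}\sqrt\delta$. Put $\Phi=[H]$. Then
\begin{align*}
\Phi(U_\delta\psi)-\Phi(\psi)&=\ps{U_\delta\psi,(\Phi U_\delta-U_\delta\Phi)\psi},\\
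E|(\Phi U_\delta-U_\delta\Phi)\psi|^2&=\big\langle\psi,\big(P_\delta(\Phi^2)-\Phi\,P_\delta\Phi-(P_\delta\Phi)\Phi+\Phi^2\big)\psi\big\rangle .
\end{align*}
Applying the operator bound to $H$ and to $H^2$, we get
\begin{equation}\label{eq:short}
\limsup_N\frac1NE\big|[H](\omega(\delta))-[H](\omega(0))\big|\le C\|H\|_{C^2}\,\delta^{1/4}.
\end{equation}

\paragraph{Concentration.}
Let $\Psi=P_{t-\delta}[H]-[H_\delta]$. By \eqref{eq:cond}, in $L^1$,
\[
[H](\omega(t))=[H_\delta](\omega(\delta))+\Psi(\bo_\delta)+2\ps{\Psi\bo_\delta,\xi_\delta}+\Psi(\xi_\delta)+o(N).
\]
The third term is $O(\sqrt N)$ by \eqref{eq:apriori}. Diagonalizing $\Psi$ gives $E|\Psi(\xi_\delta)|\le C_\delta N\|\Psi\|_N$, which is $o(N)$ by Proposition \ref{prop:hom}(i). The second term is deterministic. By \eqref{eq:short}, $\frac1N[H](\omega(t))$ is therefore within $C\delta^{1/4}+o(1)$ of a deterministic number in $L^1$. As $\delta$ is arbitrary, it concentrates around its mean. \qed

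\subsection{Convergence of the covariances}

\begin{lem}\label{lem:cov}
Let $\mathsf C_t=E[\xi_t\xi_t^T]$. Locally uniformly in $t>0$,
\[
\max_{x,y}\big|(\mathsf C_t)_{xy}-\theta(t,x/N)\mathbf 1_{x=y}\big|\to0 .
\]
\end{lem}

\begin{proof}
By \eqref{eq:apriori}, $\|\mathsf C_t\|_\op$ is locally bounded. The adjoint of \eqref{eq:LF} gives
\[
\partial_t\mathsf C_t=N^2L^*\mathsf C_t+4N^2\sum_\alpha c_\alpha\ps{\nu_\alpha,\bo_t}^2\nu_\alpha\nu_\alpha^T,
\]
and the source has norm $O(\sqrt N)$ by \eqref{eq:apriori}. Use Duhamel's formula from time $t/2$, and Proposition \ref{prop:smooth} for the reversed chain. Since $(t-s)^{-1/2}$ is integrable, we get $\cE(\mathsf C_t)^{1/2}=O(N^{-1/2})$.

By Lemma \ref{lem:sob}(iii), the off-diagonal entries tend to zero and the diagonal is asymptotically equicontinuous. Its weak limit is $\se-\rho^2/2=\theta$, by the convergence of the mean energy and Lemma \ref{lem:mean}.
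\end{proof}

\subsection{Proof of Theorem \ref{th:hydro}(ii)}

Let $v=\sum_iz_i\be_{x_i}$ with fixed $z_i\in\R$. Put $t_1=t/2$ and $\psi_s=\bar U_{s-t_1}\omega(t_1)$ for $s\ge t_1$. By part (i), we may restart the chain at time $t_1$. Lemmas \ref{lem:mean} and \ref{lem:cov} then give, in probability,
\begin{equation}\label{eq:var}
\ps{v,\psi_t}-\sum_iz_i\rho(t,u_i)\mathbf 1_{x_i\notin\Lambda}\to0,\qquad
\operatorname{Var}\big(\ps{v,\omega(t)}\,\big|\,\omega(t_1)\big)\to\sum_iz_i^2\theta(t,u_i).
\end{equation}
Given $\omega(t_1)$, the variable $\ps{v,\omega(t)-\psi_t}$ is the increment of the backward martingale \eqref{eq:back} on $[t_1,t]$. Its bracket is
\[
\mathcal B=\int_{t_1}^t\sum_\alpha w_\alpha(s)\ps{\nu_\alpha,v_s}^2ds,\qquad w_\alpha(s)=4N^2c_\alpha\ps{\nu_\alpha,\psi_s}^2 .
\]
The conditional variance in \eqref{eq:var} is $E[\mathcal B\,|\,\omega(t_1)]$. By (M2), it remains to bound the jumps and to prove that $\mathcal B-E[\mathcal B\,|\,\omega(t_1)]\to0$.

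\paragraph{The weights.}
They are functions of $\omega(t_1)$, and so are independent of $(v_s)_{s\ge t_1}$. By Lemma \ref{lem:linear}, $\int\sum_\alpha w_\alpha\,ds\le CN$. Write $\ps{\nu_\alpha,\psi_s}=\ps{\nu_\alpha,\bo_s}+\ps{\bar U^T_{s-t_1}\nu_\alpha,\xi_{t_1}}$. By duality, the last bound of Lemma \ref{lem:linear} says that $|\bar U_r^T\nu_\alpha|^2\le C(1+N^2r)^{-3/2}$. With \eqref{eq:apriori}, this gives
\[
\|w_\alpha(s)\|_{L^2}\le k_N(s):=C+\frac{CN^2\sqrt{\log N}}{(1+N^2(s-t_1))^{3/2}} .
\]
We have $\int k_N\le C\sqrt{\log N}$ and $\int k_N^2\le CN^2\log N$. Also $k_N\le C$ on $[3t/4,t]$.

\paragraph{The jumps.}
By independence,
\[
N^2\int\sum_\alpha c_\alpha EJ_\alpha^4\le CN^{-2}\int_{t_1}^tk_N(s)^2\sum_\alpha E\ps{\nu_\alpha,v_s}^4ds .
\]
The last sum is always bounded. For $s\le3t/4$ it is at most $CN^{-1}\log N$, by Proposition \ref{prop:spread} and Lemma \ref{lem:linear}. So the whole expression is $O(N^{-1}\log^2N)$.

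\paragraph{The bracket.}
The process $\omega^*(r)=\sqrt N\,v_{t-r}$ is a reversed chain. Its initial state is associated with $(\sum_iz_i^2\delta_{u_i},0)$. Let $\theta^*$ be its macroscopic temperature, and fix $\eps<t/4$. The times $s\ge t-\eps$ contribute at most $C\eps$ to $E\mathcal B$.

For $r=t-s\ge\eps$, condition on $\omega(t_1)$ and apply \eqref{eq:cond} to $\omega^*$, with $\delta=\eps/2$ and $F=\sum_\alpha w_\alpha(s)\nu_\alpha\nu_\alpha^T$. Here $\|F\|+|F\,E\omega^*(r)|\le C_\eps(\sum_\alpha w_\alpha^2)^{1/2}$. So in $\mathcal B$ we may replace $N\ps{\nu_\alpha,v_s}^2$ by
\[
E\big[\ps{\nu_\alpha,\omega^*(r)}^2\,\big|\,\omega^*(\eps/2)\big],
\]
at a cost in $L^1$ of at most $C_\eps N^{-1/2}\sqrt{\log N}\int k_N\to0$.

These conditional expectations are bounded by $C_\eps$, by \eqref{eq:apriori}. Restart $\omega^*$ at time $\eps/2$. Lemma \ref{lem:cov} shows that their distance to $\theta^*(r,u_\alpha)$ tends to zero in probability, uniformly in $\alpha$ and in $r\in[\eps,t]$. Since $\int\sum_\alpha w_\alpha\le CN$, we get
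\[
\limsup_NE\Big|\mathcal B-\frac1N\int_{t_1}^{t-\eps}\sum_\alpha w_\alpha(s)\,\theta^*(t-s,u_\alpha)\,ds\Big|\le C\eps .
\]
The subtracted term is a function of $\omega(t_1)$. Hence $\mathcal B-E[\mathcal B\,|\,\omega(t_1)]\to0$ in $L^1$, and the proof is complete. \qed

\appendix

\section{Moment bounds}\label{app:mom}

We prove Lemma \ref{lem:mom}, starting with the bounds on the mean.

In Case I, fix $x$ and let $\Omega$ be the diagonal matrix with entries $e^{-\eta\operatorname{dist}(x,y)}$, $y\in\T_N$. Then $\|\Omega\bar A\Omega^{-1}-\bar A\|_\op\le C\eta$. For small $\eta$ it follows that
\[
|\bo_s(x)|\le|\Omega\bo_s|\le e^{-cN^2s}|\Omega\bo_0|\le Ce^{-cN^2s}.
\]

In Case II, let $d_x=N(\bo(x+1)-\bo(x-1))$ for odd $x$, and let $\nabla V$ be the discrete gradient along $\Lambda$. Equations \eqref{eq:wave} give
\[
\frac d{ds}\Big(\sum_{x\in\Lambda}a_x^2d_x^2+|\nabla V|^2\Big)=-4\gamma N^2|\nabla V|^2 .
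\]
By (F2), the quantity in brackets is initially $O(N)$. So $\sum_xd_x^2\le CN$ and $N\int_0^T|\nabla V|^2\le C$. The second line of \eqref{eq:wave}, solved from $V_0=0$, gives $|V_s|^2\le CN$. Then \eqref{eq:sob} gives $\int_0^T\max_xV_s(x)^2ds\le C$. The bounds on $\mu$ follow in both cases.

Next write $\xi_t=U_t\xi_0+(U_t-\bar U_t)\bo_0$. For the first term, condition on the clocks and use (F1) with the vector $U_t^Tv$. For the second, the jumps in \eqref{eq:back} satisfy $\sum_\alpha|J_\alpha|^p\le C_p|v|^p\mu(s)^2$ for $p\ge2$, and we apply (M1). Hence $\|\ps{v,\xi_t}\|_{L^p}\le C_p|v|$.

The jumps \eqref{eq:J} now satisfy $\|J_\alpha\|_{L^p}\le C_pz_\alpha$, where $z_\alpha(r)=|F_{r,\alpha}|+|\beta_\alpha(r)|$. By (M1) and the inequalities of Minkowski and Young,
\begin{equation}\label{eq:Mp}
\|\cM_t-\cM_s\|_{L^p}\le C_p\Big(N^2\int_s^t\sum_\alpha c_\alpha z_\alpha^2\,dr\Big)^{1/2}+C_p\sup_{\alpha,\ s\le r\le t}z_\alpha(r).
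\end{equation}
By \eqref{eq:Fg} the right side is at most $C_p(\|F\|+|g|)$. By (F1) and \eqref{eq:Fg}, so is $\|\cM_0\|_{L^p}$. Since $\cM_t=\Xi_t(F,g)$, the lemma follows. \qed

\section{Tightness}\label{app:tight}

We prove Proposition \ref{prop:tight}. Let $\|H\|_\infty,\|G\|_\infty\le1$ and $\kappa=1+\|H'\|_\infty+\|G'\|_\infty$. Put $\mathcal Z_t=\Y^N_t(H)+\cR^N_t(G)$ and $g_t^\circ=[H]\bo_t+G^\bullet$, so that $\sqrt N\,\mathcal Z_t=\Xi_t([H],g_t^\circ)$. We claim that
\begin{equation}\label{eq:incr}
\|\mathcal Z_t\|_{L^p}\le C_p,\qquad\|\mathcal Z_t-\mathcal Z_s\|_{L^p}\le C_p\,\kappa\,(t-s+1/N)^{1/2}.
\end{equation}
The first bound is Lemma \ref{lem:mom}. For the second, apply Lemma \ref{lem:mart} to $([H],g_t^\circ)$, and set $\Psi_r=F_r-[H]$ and $\zeta_r=g_r-g_r^\circ$. Then
\[
\sqrt N(\mathcal Z_t-\mathcal Z_s)=\cM_t-\cM_s+\Xi_s(\Psi_s,\zeta_s).
\]

We have $\|B[H]\|^2+\cD([H])\le C\kappa^2/N$. With \eqref{eq:gap}, this gives $|\ps{\Psi,L[H]}|\le C\kappa N^{-1/2}\cD(\Psi)^{1/2}$. Since $-\partial_r\Psi=N^2L\Psi+N^2L[H]$ and $\Psi_t=0$, we obtain
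\begin{equation}\label{eq:Psi}
\sup_{s\le r\le t}\|\Psi_r\|^2+N^2\int_s^t\cD(F_r)\,dr\le C\kappa^2N(t-s).
\end{equation}
By \eqref{eq:g} and \eqref{eq:LF},
\[
-\partial_r\zeta=N^2\Big(\bar A^T\zeta+(L[H])\bo_r+\bar A^TG^\bullet+4\sum_\alpha c_\alpha\Psi_r(\nu_\alpha)\ps{\nu_\alpha,\bo_r}\nu_\alpha\Big),\qquad\zeta_t=0 .
\]
Write the source as $f+Nf'$, where $f$ is its part outside $\Lambda$. The matrix $L[H]$ is tridiagonal with entries $O(\kappa/N)$, and its diagonal vanishes in Case II. So $f=0$ in Case I, and $|f|\le C\kappa|V_r|\le C\kappa\sqrt N$ in Case II. Also $|f'|\le C\kappa\sqrt N+CN\mu(r)\|\Psi_r\|$. By \eqref{eq:vec}, \eqref{eq:Psi} and Lemma \ref{lem:mom},
\[
\sup_{s\le r\le t}|\zeta_r|^2+N^2\int_s^t|\zeta^\Lambda_r|^2dr\le C\kappa^2N(t-s).
\]
Finally,
\[
\beta_\alpha=\ps{\nu_\alpha,\zeta_r}+\ps{[H]_\alpha,\bo_r}-\Psi_r(\nu_\alpha)\ps{\nu_\alpha,\bo_r},
\]
and the middle term is $O(\min(1,\kappa/N))$. Hence $N^2\int_s^t\sum_\alpha c_\alpha z_\alpha^2\le C\kappa^2N(t-s)$ and $z_\alpha\le C+|\zeta_r|$. Now \eqref{eq:incr} follows from \eqref{eq:Mp} and Lemma \ref{lem:mom}.

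Choose $1/2<k'<k$ and $0<\eta<\min(1,k'-1/2)$. Interpolate between the two bounds in \eqref{eq:incr}, and sum over Fourier modes. For $\mathbf Z=(\Y^N,\cR^N)$ and every $p\ge2$, this gives
\[
\big\|\,\|\mathbf Z_t\|_{-k'}\big\|_{L^p}\le C_p,\qquad\big\|\,\|\mathbf Z_t-\mathbf Z_s\|_{-k'}\big\|_{L^p}\le C_p(t-s+1/N)^{\eta/2}.
\]
Let $\hat{\mathbf Z}$ be the linear interpolation of $\mathbf Z$ on the grid of mesh $TN^{-7}$. Its increments are bounded in $L^p$ by $C_p|t-s|^{\eta/14}$. By Kolmogorov's criterion with large $p$, and the compactness of $\mathfrak H_{-k'}\subset\mathfrak H_{-k}$, the sequence $\hat{\mathbf Z}$ is tight in the space of continuous paths.

It remains to compare $\mathbf Z$ with $\hat{\mathbf Z}$. Dirac masses are bounded in $\mathfrak H_{-k}$. So between rings of the clocks, $\|\partial_t\mathbf Z\|_{-k}\le CN^2(N+|\omega(0)|^2)$. The total rate of the clocks is $O(N^3)$. With probability $1-O(1/N)$, no cell of the grid contains two rings.

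Flips do not change $\mathbf Z$. An exchange changes it by at most $CN^{-1/2}(\omega_x^2+\omega_{x+1}^2)$. By Lemma \ref{lem:mom}, the expected sum of the eighth powers of these jumps is $O(N^3N^{-4})$. Hence $\sup_{t\le T}\|\mathbf Z_t-\hat{\mathbf Z}_t\|_{-k}\to0$ in probability. \qed

\end{document}
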